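\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\ic}{\mathcal{I}}
\newcommand{\jc}{\mathcal{J}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Pn}{\mathbb{P}^n}
\newcommand{\Pq}{\mathbb{P}^4}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Smooth divisors and Hartshorne's conjecture.]{Smooth divisors and Hartshorne's conjecture in arbitrary codimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction.}

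The ground field is $\mathbb{C}$.

Let $X\subset\Pn$ be a smooth connected variety of dimension $m$, codimension $c\geq 2$ and degree $d$. Hartshorne's conjecture (\cite{H}) predicts that $X$ is a complete intersection if $m>2c$. In codimension two there are numerical criteria which apply to varieties of arbitrarily large degree in a fixed $\Pn$ (Ran \cite{Ran}, Holme--Schneider \cite{HS}). In particular Ellia, Franco and Gruson (\cite{EFG}, Thm.~1.4) proved that, for $c=2$ and $m\geq 4$, a smooth divisor of a hypersurface of degree $s$ is a complete intersection once $d$ is large with respect to $s$. For $c\geq 3$ the numerical criteria known to us (\cite{BEL}, \cite{ESS}, \cite{Fe}) require the degree, or the degrees of the equations, to be bounded in terms of $n$. So they reach only a limited family in each $\Pn$.

This paper proves criteria with no bound on the degree, in every codimension. If $m\geq c+2$ then $\omega_X\simeq\oc_X(e)$ for some integer $e$, and our main result is the following alternative.

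\medskip
\noindent 1) (Speciality theorem, Thm.~\ref{Spec}.) \emph{Let $m\geq c+2$. Either
$$e+n+1\leq 2c^2\,d^{\frac{m+1}{2m-c}},$$
or $X$ is numerically a hypersurface section of a variety $W\subset \Pn$ of dimension $m+1$ which has only isolated singularities and is smooth along $X$.}
\medskip

The exponent is close to $\frac12$ for $m\gg c$, whereas Castelnuovo's bound for $e$ is linear in $d$. In the second case a general hyperplane section of $W$ is smooth of dimension $m$ and codimension $c-1$, and $X$ is a complete intersection as soon as this section is one. This allows an induction on the codimension, which gives:

\medskip
\noindent 2) (Thm.~\ref{Div}, Thm.~\ref{Flag}.) If $m\geq c+2$, a smooth divisor of large degree of \emph{any} variety $V\subset\Pn$ of dimension $m+1$ misses the singular locus of $V$ and is numerically a hypersurface section. If $X$ lies in a flag of varieties whose degrees grow fast enough, then $X$ is a complete intersection.

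\medskip
\noindent 3) (Thm.~\ref{Roots}.) Hartshorne's conjecture holds, in every codimension and in its whole range, for the varieties whose normal bundle has well separated Chern roots. Each root has to exceed a power of the sum of the smaller ones, with an exponent which tends to $1$ as $m\to\infty$.
\medskip

We do not prove the conjecture itself: the induction stops when the two largest Chern roots have comparable size.

The last section deals with the other end of the range. By \cite{EFG}, Thm.~2.1, the biliaison classes of smooth threefolds on the hypersurfaces of degree $s$ of $\bP^5$ form a limited family. The case of surfaces in $\Pq$ is left open there (Remark~2.2).

\medskip
\noindent 4) (Thm.~\ref{Quintic}.) The statement is false in $\Pq$, already for $s=5$.
\medskip

The proof of 1) has two steps. First, Bogomolov's inequality gives a very positive invertible subsheaf of the normal bundle, and we show that it is a subbundle (Lemma~\ref{Pos}). The idea of playing the global generation of the normal bundle against a linear recurrence comes from \cite{HS} and from the positivity lemma of \cite{EFG}. There the recurrence is the one satisfied by the Segre classes of a rank two bundle. In higher rank we replace it by a system of inequalities on an exceptional divisor. Second, we integrate the subbundle (Prop.~\ref{Int}). This uses primitive multiple structures as in \cite{BF}, and the algebraization of formal subschemes by counting sections, as in \cite{Hcd} and \cite{Bost}. Hilbert functions of thickenings and factorizations of the Chern polynomial are also used by Fedorov (\cite{Fe}) for $d<m$.

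\section{Positivity lemma and two inequalities.}

\begin{notations}
\label{Not}
Throughout, $X\subset\Pn$ is smooth and connected, of dimension $m$, codimension $c$ and degree $d$. We denote by $\ic$ its ideal sheaf, by $N$ its normal bundle and by $h$ the hyperplane class. Pull-backs of classes are denoted by the same letters, and $\equiv$ is numerical equivalence. For $m\geq c$ we set
$$\gamma_j=\frac{c_j(N)\,h^{m-j}}{d},\qquad P_X(t)=t^c-\gamma_1t^{c-1}+\dots+(-1)^c\gamma_c .$$
The complex roots of $P_X$ are the \emph{Chern roots} of $X$. For a complete intersection they are the degrees of the equations. The self-intersection formula reads $c_c(N)=dh^c$, so $\gamma_c=d$. The bundles $N(-1)$ and $N$ are globally generated. We will use the following results.

\smallskip
(B) (Barth--Larsen, \cite{Ba}, \cite{Lar}.) The map $H^i(\Pn,\bZ)\to H^i(X,\bZ)$ is bijective for $i\leq m-c$. So if $m\geq c+2$ then $\Pic X=\bZ\,\oc_X(1)$ and $\gamma_1=e+n+1$. If $m\geq c+4$ then $c_2(N)=\gamma_2h^2$.

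\smallskip
(P) (\cite{Fu}, Thm.~12.1 and Example~12.1.7.) On a projective variety, a product of Chern classes of globally generated bundles has non-negative degree on every effective cycle. If $C\subset N$ is an irreducible cone of dimension at least $c$, its intersection $0_N^![C]$ with the zero section has strictly positive degree with respect to $h$.
\end{notations}

\begin{lemma}[positivity lemma]
\label{Pos}
Let $c\geq 2$ and $m\geq c+2$. Let $b\geq0$ be a real number such that $c_2(N)\cdot S\leq b\deg S$ for every surface $S\subset X$. Assume that $t^2-\gamma_1t+b$ has two real roots $\alpha<\beta$ and that
$$\beta^{\,m-c}>\alpha^m d .$$
Then $N$ has a line subbundle $L\simeq\oc_X(\ell)$ with $\ell\geq\beta$.
\end{lemma}

\begin{proof}
Note that $\alpha\geq 0$ and $\beta>\gamma_1/2\geq c/2\geq1$.

\emph{Step 1: a subsheaf.} Let $G_1,G_2,\dots$ be the graded pieces of the Harder--Narasimhan filtration of $N$. Let $r_j$ be the rank of $G_j$ and write $c_1(G_j)=r_j\mu_jh$. Since $N$ is globally generated, $\mu_1>\mu_2>\dots\geq0$. Bogomolov's inequality for semistable torsion free sheaves (\cite{HL}, Thm.~7.3.1) says that
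$$(c_1(G_j)^2-2c_2(G_j))\,h^{m-2}\leq r_j\mu_j^2\,d .$$
The class $c_1^2-2c_2$ is additive, hence
$$\gamma_1^2-2\gamma_2\leq\sum r_j\mu_j^2\leq\mu_1\gamma_1 .$$
As $\gamma_2\leq b<\gamma_1^2/4$, we get $\mu_1>\gamma_1/2$. This forces $r_1=1$. So $L:=G_1$ is a saturated subsheaf of rank one. It is reflexive, hence $L\simeq\oc_X(\ell)$ with $\ell=\mu_1$. Put $q=\gamma_1-\ell\geq 0$. We also have $\sum r_j\mu_j^2\leq\ell^2+q^2$, which gives $\ell q\leq\gamma_2\leq b$. Together with $\ell>\gamma_1/2$ this means $\ell\geq\beta$ and $q\leq\alpha$.

\emph{Step 2: $L$ is a subbundle.} Let $Z$ be the zero scheme of the corresponding section of $N(-\ell)$, and assume $Z\neq\emptyset$. Let $Z_0$ be an irreducible component of $Z$ and let $z$ be its dimension. Since $N$ has rank $c$ and $L$ is saturated,
$$m-c\leq z\leq m-2 .$$
Let $Y\to X$ be the blowing-up of $Z$, with exceptional divisor $D$. On $Y$ the sheaf $L(D)$ is a subbundle of $N$. The quotient $Q$ is globally generated, and so is $M:=c_1(Q)=qh-D$. Whitney's formula $c_2(N)=c_2(Q)+(\gamma_1h-M)M$ can be written
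\begin{equation}
\label{whitney}
M^2-\gamma_1hM+c_2(N)=c_2(Q).
\end{equation}
Choose an irreducible component $T$ of $D$ which maps onto $Z_0$, and set
$$u_i=M^{m-1-z+i}\,h^{z-i}\cdot T,\qquad -1\leq i\leq z .$$
Then $u_{-1}=0$, because $h^{z+1}$ vanishes on $Z_0$. Also $u_0\geq1$, because $M$ is ample on the fibres of $T\to Z_0$.

For $0\leq i\leq z-1$ the class $M^{m-2-z+i}h^{z-i-1}\cdot T$ is represented by an effective $2$-cycle. We evaluate (\ref{whitney}) on it. By (P) and the definition of $b$ we obtain $u_{i+1}-\gamma_1u_i+bu_{i-1}\geq0$, that is
$$u_{i+1}-\beta u_i\geq\alpha\,(u_i-\beta u_{i-1}).$$
By induction $u_{i+1}\geq\beta u_i$ for all these $i$, so $u_z\geq\beta^z\geq\beta^{m-c}$.

On the other hand $M$ is nef and $qh-M=D$ is effective, so $M^{j+1}h^{m-j-1}\leq qM^jh^{m-j}$ for $0\leq j<m$. Therefore
$$u_z\leq M^{m-1}D=qM^{m-1}h-M^m\leq q^md\leq\alpha^md .$$
This contradicts the hypothesis.
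\end{proof}

The next lemma provides a value of $b$ which is always admissible. It is a form of the double point formula.

\begin{lemma}
\label{c2}
Let $c\geq2$. For every surface $S\subset X$ one has $c_2(N)\cdot S\leq\binom c2\,d\deg S$.
\end{lemma}

\begin{proof}
Let $B$ be the blowing-up of the diagonal of $X\times X$ and $\varepsilon$ its exceptional divisor. Let $p:B\to X$ be the first projection, which is smooth, and let $h_1,h_2$ be the two hyperplane classes. Put $\lambda=h_2-\varepsilon$. The secant lines define a rank two subbundle of $\oc_B^{n+1}$, which is an extension of $\oc(-\lambda)$ by $\oc(-h_1)$. The quotient $U$ is globally generated, and $c(U)=(1-h_1)^{-1}(1-\lambda)^{-1}$.

Write $c(T_X)^{-1}=\sum s_a$. Then $p_*((-\varepsilon)^{m+a})=-s_a$, and $h_1=h_2$ on $\varepsilon$. So $p_*\lambda^m=d-1$, and for $j>0$
$$p_*\lambda^{m+j}=-\sum_a\binom{m+j}{m+a}h^{j-a}s_a=-c_j(N(-1)).$$
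The last equality holds because
$$c(N(-1))=(1-h)^{-1}c(T_X(-1))^{-1}=\sum_a s_a(1-h)^{-m-a-1}.$$
Writing $C_j=c_j(N(-1))$ we find
$$p_*c_{m+2}(U)=dh^2-(h^2+C_1h+C_2).$$
By (P) this class is non-negative on $S$, and so are $C_1h$ and $C_2$. Since $c_2(N)=\binom c2h^2+(c-1)C_1h+C_2$, the lemma follows.
\end{proof}

\begin{lemma}
\label{lower}
Let $m\geq c$. If $X$ lies on an integral variety $V$ of dimension $m+1$ and degree $s$, then $\gamma_1\geq d/s$.
\end{lemma}

\begin{proof}
The normal cone $C_XV\subset N$ has pure dimension $m+1$. The class $0_N^![C_XV]$ is the intersection product of $X$ and $V$ in $\Pn$, so it has degree $sd$. Let $C$ be a component of $C_XV$ which dominates $X$. By (P), $0_N^![C]$ has degree at most $sd$.

Let $Y$ be the variety of lines of the cone $C$. The map $Y\to X$ is generically finite, of degree $g\geq1$. On $Y$ the quotient $Q$ of $N$ by the tautological line subbundle is globally generated, and $0_N^![C]$ is the direct image of $c_{c-1}(Q)$. Hence
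$$gd^2=c_c(N)h^{m-c}\cdot Y=(\gamma_1h-c_1(Q))\,c_{c-1}(Q)\,h^{m-c}\leq\gamma_1sd,$$
provided $c_1(N)\equiv\gamma_1h$. This holds by (B) when $m\geq c+2$, which is the only case we shall use.

For completeness, here is the general case. Let $\Gamma\subset V_\Gamma$ be the sections of $X\subset V$ by a general $\bP^{c+1}$. The same computation gives $gd^2\leq c_1(N)c_{c-1}(Q)h^{m-c}$. Intersecting with the nef class $c_1(N)h^{m-c}$ the equality $0_N^![C_XV]=sh^{c-1}$ in the cohomology of $X$, and using (P), we bound the right hand side by $s\,c_1(N)h^{m-1}=s\deg N|_\Gamma=\gamma_1sd$.
\end{proof}

\section{Integration of a line subbundle of the normal bundle.}

\begin{definition}
\label{DefSec}
Let $W\subset\Pn$ be an integral variety of dimension $m+1$ containing $X$, and let $\ell$ be a positive integer. We say that $X$ is a \emph{numerical section of degree $\ell$} of $W$ if $W$ is smooth at every point of $X$ and the Cartier divisor $X$ satisfies $X\equiv\ell h$ on $W$.
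\end{definition}

In this situation $d=\ell\deg W$. The divisor $X$ is ample, so it meets every curve of $W$. Hence $W$ has only finitely many singular points.

\begin{proposition}
\label{Int}
Let $c\geq2$ and $m\geq c+2$. Assume that $N$ has a line subbundle $L\simeq\oc_X(\ell)$ with $\ell\geq\gamma_1/2$. Then $X$ is a numerical section of degree $\ell$ of a variety $W$. Every hypersurface of degree less than $\ell$ which contains $X$ contains $W$.
\end{proposition}

\begin{proof}
Let $Q=N/L$. It is globally generated of rank $c-1$, and $\det Q\simeq\oc_X(q)$ with $q=\gamma_1-\ell\leq\ell$. For $k\geq2$ the bundle
$$Q^*\otimes L^k\simeq(\wedge^{c-2}Q)(k\ell-q)$$
is ample. Le Potier's theorem (\cite{Laz}, Thm.~7.3.5) says that the dual of an ample bundle of rank $r$ has no cohomology in degrees $\leq m-r$. Hence
\begin{equation}
\label{vanishing}
H^1(X,Q\otimes L^{-k})=0\qquad\text{for }k\geq2 .
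\end{equation}

\emph{Step 1: multiple structures.} We construct ideal sheaves $\ic=\jc_0\supset\jc_1\supset\jc_2\supset\cdots$ such that, locally, $\jc_k=(x^{k+1},y_1,\dots,y_{c-1})$ for suitable generators $x,y_1,\dots,y_{c-1}$ of $\ic$.

Define $\jc_1\supset\ic^2$ by $\jc_1/\ic^2=Q^*$. Assume that $\jc_k$ is constructed, $k\geq 1$. Then $\jc_k/\ic\jc_k$ is a vector bundle on $X$, with local basis $x^{k+1},y_1,\dots,y_{c-1}$. The inclusions $\ic^{k+1}\subset\jc_k\subset\jc_1$ give an exact sequence
$$0\to L^{-k-1}\to\jc_k/\ic\jc_k\to Q^*\to0 .$$
It splits by (\ref{vanishing}). Choose a retraction, and let $\jc_{k+1}$ be the kernel of the resulting surjection $\jc_k\to L^{-k-1}$. Locally $\jc_{k+1}=(x^{k+2},y_1-f_1x^{k+1},\dots,y_{c-1}-f_{c-1}x^{k+1})$ for some functions $f_i$, as required.

Let $X_k$ be the subscheme defined by $\jc_k$ and put $\jc_{-1}=\oc_{\Pn}$. The ideal $\jc_{i-1}/\jc_k$ of $\oc_{X_k}$ is the $i$-th power of the ideal of $X$, for $i\leq k$. The associated graded algebra is $\bigoplus_{i\leq k}L^{-i}$.

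\emph{Step 2: the variety $W$.} Let $\mathfrak p$ be the ideal generated by the forms which vanish on every $X_k$. A form of degree $t$ outside $\mathfrak p$ is a section of $\jc_{k-1}(t)$ but not of $\jc_k(t)$, for some $k\geq0$. It then has a non-zero leading term in $H^0(\oc_X(t-k\ell))$. Leading terms multiply and $X$ is integral, so $\mathfrak p$ is prime. If $t<\ell$ only $k=0$ is possible, so a form of degree $t<\ell$ vanishing on $X$ belongs to $\mathfrak p$.

Let $W$ be the integral variety defined by $\mathfrak p$. Its Hilbert function is at most
$$\sum_{k\geq0}h^0(\oc_X(t-k\ell))=\frac d\ell\cdot\frac{t^{m+1}}{(m+1)!}+O(t^m).$$
Since $W$ contains the scheme $X_1$, it is different from $X$. We conclude that
\begin{equation}
\label{degW}
\dim W=m+1,\qquad\deg W\leq d/\ell .
\end{equation}

\emph{Step 3: $W$ is smooth along $X$.} As $W$ contains every $X_k$, the normal cone $C_XW\subset N$ contains the total space of $L$. So $[C_XW]=[L]+R$, where $R$ is an effective cycle of cones of dimension $m+1$. We have $0_N^![L]=c_{c-1}(Q)$, and $\ell h\,c_{c-1}(Q)=c_c(N)=dh^c$. So $0_N^![L]$ has degree $d^2/\ell$, and B\'ezout's theorem gives
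$$d\deg W=\frac{d^2}{\ell}+\deg 0_N^!R .$$
By (P) and (\ref{degW}) it follows that $R=0$ and $\deg W=d/\ell$.

Let $p\in X$, let $A=\oc_{W,p}$ and let $I\subset A$ be the ideal of $X$. Choose $x\in \ic_p$ whose differential is non-zero on the line $L_p$. The cone $C_XW$ is supported on $L$, so near $p$ the linear form $x$ vanishes on it only along the zero section. Thus $I^{k+1}=xI^k+I^{k+2}$ for large $k$, and $I^{k+1}=xI^k$ by Nakayama's lemma. So $I$ is the only minimal prime of $(x)$, and the multiplicity $e(x;A_I)$ equals $e(I;A_I)$. The latter is $1$ because $[C_XW]=[L]$.

Let $t_1,\dots,t_m\in A$ lift a regular system of parameters of $A/I$. The associativity formula for multiplicities (\cite{Na}, Thm.~24.7) gives
$$e(x,t_1,\dots,t_m;A)=e(x;A_I)\,e(t_1,\dots,t_m;A/I)=1 .$$
So $A$ has multiplicity one. It is a local ring of an integral variety, hence unmixed. An unmixed local ring of multiplicity one is regular (\cite{Na}, Thm.~40.6).

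\emph{Step 4: the class of $X$.} Now $X$ is a Cartier divisor of $W$ with normal bundle $L$. Put $\Delta=X-\ell h$. Then $\Delta h^m=d-\ell\deg W=0$. The restriction of $\Delta$ to $X$ is trivial, so
$$\Delta^2h^{m-1}=\Delta Xh^{m-1}-\ell\Delta h^m=0 .$$
By the generalized Hodge index theorem (\cite{Kl}, \S7), a Cartier divisor on a projective variety which satisfies these two equalities is numerically trivial.
\end{proof}

\begin{lemma}
\label{Descent}
Let $c\geq 2$ and $m\geq c+2$. Let $X$ be a numerical section of degree $\ell$ of $W$, and let $X'\subset\bP^{n-1}$ be a general hyperplane section of $W$. Then:
\begin{enumerate}
\item $X'$ is smooth and connected, of dimension $m$ and codimension $c-1$;
\item $P_X(t)=(t-\ell)P_{X'}(t)$;
\item if $X'$ is a complete intersection, so is $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) This is Bertini's theorem, since $W$ has finitely many singular points.

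2) Let $N_W$ be the normal bundle of the smooth locus of $W$. Take a resolution of $W$ which is an isomorphism over this locus, and extend $N_W$ to a coherent sheaf on it. On the resolution $X\equiv\ell X'$, so
$$\frac{c_j(N_W)h^{m-j}\cdot X}{d}=\frac{c_j(N_W)h^{m-j}\cdot X'}{\deg X'} .$$
The normal bundle of $X'$ in $\bP^{n-1}$ is $N_W|_{X'}$. The bundle $N$ is an extension of $N_W|_X$ by a line bundle of class $\ell h$. We conclude by Whitney's formula.

3) We have $H^1(\ic_{X'}(t))=0$ for all $t$, so the maps $H^1(\ic_W(t-1))\to H^1(\ic_W(t))$ are surjective. As $W$ is integral, $H^1(\ic_W(t))=0$ for $t<0$, hence for all $t$. So the homogeneous ideal of $W$ restricts onto that of $X'$, and by Nakayama's lemma it has $c-1$ generators.

The affine cone over $W$ is then a complete intersection of dimension $m+2$, whose singular locus has dimension at most one. A local complete intersection ring which is factorial in codimension $\leq3$ is factorial (Grothendieck, \cite{SGA2}, XI, 3.14). So the homogeneous prime ideal of $X$ in this cone, which has height one, is principal.
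\end{proof}

\section{Application to Hartshorne's conjecture.}

\begin{theorem}[Speciality theorem]
\label{Spec}
Let $X\subset\Pn$ be smooth and connected, of degree $d$, codimension $c\geq2$ and dimension $m\geq c+2$. Write $\omega_X\simeq\oc_X(e)$ and assume
$$e+n+1>2c^2\,d^{\frac{m+1}{2m-c}} .$$
Then $X$ is a numerical section of degree $\ell>(e+n+1)/2$ of a variety $W$. Every hypersurface of degree less than $\ell$ which contains $X$ contains $W$.
\end{theorem}

\begin{proof}
By Lemma~\ref{c2} we can take $b=\binom c2d$ in Lemma~\ref{Pos}. Since $\frac{m+1}{2m-c}>\frac12$, we have $\gamma_1^2>4b$. The roots of $t^2-\gamma_1t+b$ satisfy $\beta>\gamma_1/2$ and $\alpha=b/\beta\leq c^2d/\gamma_1$. The hypothesis gives
$$\gamma_1^{2m-c}>(2c^2)^{2m-c}d^{m+1}\geq2^{m-c}c^{2m}d^{m+1},$$
hence
$$\beta^{m-c}>(\gamma_1/2)^{m-c}>(c^2d/\gamma_1)^md\geq\alpha^md .$$
Now apply Lemma~\ref{Pos} and Proposition~\ref{Int}.
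\end{proof}

\begin{corollary}
Let $c\geq 2$ and $m\geq c+2$. The inequality $e+n+1\leq2c^2d^{\frac{m+1}{2m-c}}$ holds in each of the following cases:
\begin{enumerate}
\item $X$ is non-degenerate and $d$ is prime;
\item $X$ has no integral Chern root;
\item $X$ is not a complete intersection, and its codimension is minimal among the smooth $m$-folds with this property.
\end{enumerate}
\end{corollary}

\begin{proof}
Otherwise $X$ is a numerical section of degree $\ell>1$ of some $W$. In the first case $d=\ell\deg W$ forces $W$ to be linear, which is impossible. The other two cases contradict Lemma~\ref{Descent}.
\end{proof}

We come to smooth divisors. No assumption is made on the singularities of $V$.

\begin{theorem}
\label{Div}
Let $c\geq2$ and $m\geq c+2$. Assume that $X$ lies on an integral variety $V\subset\Pn$ of dimension $m+1$ and degree $s$, and that
$$d>(2c^2s)^{\frac{2m-c}{m-c-1}} .$$
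Then $X$ is a numerical section of $V$. In particular $s$ divides $d$, and the singular locus of $V$ is finite and disjoint from $X$.
\end{theorem}

\begin{proof}
Put $\theta=\frac{m+1}{2m-c}$. The hypothesis reads $d^{1-\theta}>2c^2s$. By Lemma~\ref{lower} we have $\gamma_1\geq d/s>2c^2d^\theta$, so Theorem~\ref{Spec} provides $W$ and $\ell$. We have $\ell>d^\theta\geq d^{1-\theta}>s$. So $W$ lies on every hypersurface of degree $s$ containing $V$. These hypersurfaces cut out $V$ set-theoretically, as one sees by taking cones over $V$. Hence $W=V$.
\end{proof}

\begin{theorem}
\label{Flag}
Let $m\geq c+2$. Let $X=V_c\subset V_{c-1}\subset\dots\subset V_1\subset\Pn$ be integral varieties, with $V_i$ of codimension $i$ and degree $d_i$, and with $X$ smooth. If
$$d_{i+1}>\big(2(i+1)^2d_i\big)^{2+\frac{i+3}{m-i-2}}\qquad\text{for }1\leq i\leq c-1,$$
then $X$ is a complete intersection.
\end{theorem}

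\begin{proof}
We fix $m$ and argue by induction on $c$, the case $c=1$ being clear. The inequality for $i=c-1$ is the hypothesis of Theorem~\ref{Div}. So $X$ is a numerical section of $V_{c-1}$. For a general hyperplane $H$ the varieties $V_i\cap H$, $i\leq c-1$, are integral, of degree $d_i$ and codimension $i$ in $H$. The smallest one is smooth of dimension $m$, so it is a complete intersection by induction. We conclude with Lemma~\ref{Descent}.
\end{proof}

\begin{remark}
For $c=2$, Theorem~\ref{Flag} is the finiteness statement of \cite{EFG}, Thm.~1.4 (ii), where a better bound is given. The assumption $m\geq c+2$ cannot be weakened to $m\geq c+1$, whatever the bounds. Indeed there are smooth threefolds of arbitrarily large degree on quadrics of $\bP^5$ which are not complete intersections (\cite{EFG}, Remark~2.5).
\end{remark}

Our last criterion involves only the Chern numbers of $X$. The range of dimensions in it contains Hartshorne's range $m>2c$.

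\begin{theorem}
\label{Roots}
Assume $m\geq c+4$, or $c=2$ and $m\geq4$. Let $a_1,\dots,a_c$ be the Chern roots of $X$, with $|a_1|\leq\dots\leq|a_c|$, and put $\sigma_i=1+|a_1|+\dots+|a_i|$. If
$$|a_{i+1}|\geq(8\sigma_i)^{\frac{m+i}{m-i-2}}\qquad\text{for }1\leq i\leq c-1,$$
then $X$ is a complete intersection.
\end{theorem}

\begin{proof}
We fix $m$ and argue by induction on $c$, the case $c=1$ being clear. Let $c\geq2$, and write $a=a_c$, $\sigma=\sigma_{c-1}$. Then $|a|\geq8\sigma$. So $a$ is the only root of maximal modulus of the real polynomial $P_X$, and it is real. It is positive because the sum $\gamma_1$ of the roots is. Therefore
$$\gamma_1\geq a-\sigma,\qquad\gamma_2\leq a\sigma+\tfrac12\sigma^2,\qquad d\leq a\sigma^{c-1}.$$

We have $c_2(N)=\gamma_2h^2$, by (B) or, for $c=2$, by the self-intersection formula. So we can take $b=\gamma_2$ in Lemma~\ref{Pos}. The value of $t^2-\gamma_1t+\gamma_2$ at $t=2\sigma$ is at most $\sigma(\frac{13}2\sigma-a)<0$. Hence its roots are real, with $\alpha<2\sigma$ and $\beta=\gamma_1-\alpha>a-3\sigma>a/2$. The hypothesis for $i=c-1$ gives
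$$a^{m-c-1}\geq(8\sigma)^{m+c-1}>2^{2m-c}\sigma^{m+c-1},$$
so
$$\beta^{m-c}>(a/2)^{m-c}>(2\sigma)^ma\,\sigma^{c-1}\geq\alpha^md .$$

By Lemma~\ref{Pos} and Proposition~\ref{Int}, $X$ is a numerical section of degree $\ell\geq\beta>\sigma$ of a variety $W$. By Lemma~\ref{Descent}, $\ell$ is a Chern root of $X$, so $\ell=a$, and a general hyperplane section $X'$ of $W$ has Chern roots $a_1,\dots,a_{c-1}$. By induction $X'$ is a complete intersection, and so is $X$.
\end{proof}

\begin{remark}
If $8\sigma_{c-1}\leq2^{\frac{m-c-1}{2c}}$, the hypothesis of Theorem~\ref{Roots} follows from the linear inequalities $|a_{i+1}|\geq16\sigma_i$. So, in fixed codimension, a constant ratio between consecutive roots is enough until the roots $a_1,\dots,a_{c-1}$ become exponentially large in $m$.
\end{remark}

\section{The biliaison classes of smooth surfaces of $\Pq$.}

For a smooth variety of codimension two, of degree $d$ and sectional genus $g$, lying on a hypersurface of degree $s$, put
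$$\mu=d(s^2-4s+d)-s(2g-2).$$
Assume that the variety is not contained in the singular locus of the hypersurface. Then $0\leq\mu\leq d(s-1)^2$ for surfaces (\cite{EP}), and $0\leq\mu\leq s(s-1)^3$ for threefolds (\cite{EFG}, Lemma~1.2). We show that for surfaces the linear growth in $d$ does occur.

\begin{theorem}
\label{Quintic}
Let $\Sigma\subset\Pq$ be the secant variety of an elliptic normal quintic; it is a hypersurface of degree $5$. For every integer $k\geq11$ congruent to $1$ modulo $5$, there is a smooth connected surface $X\subset\Sigma$ with
$$d=k^2+k+3,\qquad\mu=6k^2+8k+36 .$$
The sheaves $\ic_{X,\Sigma}(d/5)$ do not form a limited family.
\end{theorem}

\begin{proof}
Let $E$ be the elliptic curve, $o$ its origin and $S$ its symmetric square. The sum map $\rho:S\to E$ is a $\bP^1$-bundle. Let $\varphi$ be the class of a fibre, and let $x$ be the section formed by the divisors containing $o$. Then $x^2=x\varphi=1$, $\varphi^2=0$ and $K_S\equiv-2x+\varphi$.

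We recall the standard resolution of $\Sigma$ (\cite{Be}, \S1). The secant lines form a $\bP^1$-bundle $Y=\bP(\ec)$ over $S$, with a map $f:Y\to\Pq$ onto $\Sigma$. The scheme $D=f^{-1}(E)$ is a smooth divisor isomorphic to $E\times E$. On $D$ the map $f$ is the first projection, and $D\to S$ is the quotient map. Outside $D$ the map $f$ is an embedding.

Let $H$ be the class of $f^*\oc(1)$. The lines parametrized by $x$ sweep out a quartic cone, and those parametrized by $\varphi$ a cubic scroll. So $H^3=5$, $H^2x=4$, $H^2\varphi=3$, and $c_1(\ec)\equiv3x+\varphi$. The class $K_Y+D$ comes from $S$ and is trivial on $D$, hence
$$D\equiv-K_Y\equiv2H-x-2\varphi .$$

Put $a=(k^2-1)/5$ and consider a line bundle $A$ on $Y$ with
$$A\equiv aH+B,\qquad B=(k+1)x-k\varphi .$$
Let $y,z:E\times E\to E$ be the projections. For a homomorphism $u:E\times E\to E$, the numerical class $[u]$ of $u^*\oc_E(o)$ is a quadratic function of $u$. On $D$ we have $H\equiv5[y]$, $x\equiv[y]+[z]$ and $\varphi\equiv[y+z]$. The identity
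$$(k^2-1)y^2+(k+1)(y^2+z^2)-k(y+z)^2=(z-ky)^2$$
shows that $A|_D$ is numerically equivalent to the graphs $\Gamma=\{z=ky+p\}$, $p\in E$.

Tensoring $A$ with an element of $\rho^*\Pic^0E$ and moving $p$ change $A|_D(-\Gamma)\in\Pic^0(E\times E)\simeq E\times E$ by $(u,u)+(-kv,v)$, with $u,v\in E$ arbitrary. This map from $E\times E$ to itself is surjective. So we can choose $A$ and $\Gamma$ with $A|_D\simeq\oc_D(\Gamma)$.

We have $A-kD\equiv(a-2k)H+(2k+1)x+k\varphi$, and $a>2k$ since $k\geq11$. So $A(-kD)$ is the tensor product of $f^*\oc(a-2k)$, of $\oc_S((2k+1)x)$ and of the pull-back by $\rho$ of a line bundle of degree $k$. These three line bundles are globally generated, and the first is big. It follows that $A$ is big, and that it is non-negative on the curves not contained in $D$. As $\Gamma$ is nef on $D$, the bundle $A$ is nef.

Since $A-D\equiv K_Y+A$, the Kawamata--Viehweg theorem gives $H^1(A(-D))=0$. Hence some $X_0\in|A|$ cuts out $\Gamma$ on $D$. The linear system spanned by $X_0$ and $kD+|A-kD|$ has no base point outside $\Gamma$. Its general member $X$ satisfies $X\cap D=\Gamma$ as schemes. So $X$ is smooth along $\Gamma$, and it is smooth elsewhere by Bertini's theorem.

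The map $f$ is injective on $X$, because $\Gamma$ projects isomorphically onto $E$. Let $w\in\Gamma$. As $f^{-1}(E)=D$ scheme-theoretically, the kernel of $df_w$ lies in $T_wD$. It is therefore the tangent line to the fibre of the first projection. It meets $T_wX\cap T_wD=T_w\Gamma$ trivially. So $f$ embeds $X$ in $\Pq$, and $X$ is connected because two surfaces of $\Pq$ always meet.

We have $H^2B=k+4$ and $HB^2=1-k^2$. So $d=H^2A=5a+k+4=k^2+k+3$, which is divisible by $5$, and
$$5HA^2=d^2-(k+4)^2-5(k^2-1).$$
Since $HAD=H\Gamma=5$, adjunction gives $2g-2=HA^2-5+d$. Therefore
$$\mu=d(d+5)-5(2g-2)=d^2-5HA^2+25=6k^2+8k+36 .$$

Finally let $C\subset F$ be general hyperplane sections of $X\subset\Sigma$. By Riemann--Roch
$$\chi(\ic_{X,\Sigma}(\tfrac d5))-\chi(\ic_{X,\Sigma}(\tfrac d5-1))=\chi(\ic_{C,F}(\tfrac d5))=5-\frac\mu{10}.$$
So the sheaves $\ic_{X,\Sigma}(d/5)$ have infinitely many Hilbert polynomials, and they cannot form a limited family.
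\end{proof}

\end{document}
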